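\documentclass[11pt,a4paper]{amsart}
\usepackage[text={140mm,205mm},centering]{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[comma,sort]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}

\newcommand{\one}{{\bf 1}}
\newcommand{\bbr}{{\mathbb R}}
\newcommand{\bbz}{{\mathbb Z}}
\newcommand{\bbc}{{\mathbb C}}
\newcommand{\vep}{\varepsilon}
\newcommand{\E}{{\rm E}}
\newcommand{\Prob}{{\rm P}}
\newcommand{\esd}{{\rm ESD}}
\newcommand{\en}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\lR}{\underline R}
\newcommand{\uR}{\overline R}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{Rank}
\numberwithin{equation}{section}

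\begin{document}

\title[Spectral large deviations with a variance profile]{The large deviation upper bound for Gaussian matrices with a variance profile is not sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Large deviations at speed $N^2$ of the spectral distribution of an $N\times N$ Gaussian matrix with a variance profile are considered. An upper bound was obtained by Guionnet in 2002. It is shown that the matching lower bound is false, even for positive definite profiles arbitrarily close to a constant. Moreover, no effective formula can repair the bound. For generalized Wigner matrices whose profile takes two values, no algorithm approximates the rate within any constant factor. There is also a single stationary Gaussian field, with a smooth and computable spectral density, for which the rates of the associated matrices are not computable. The proofs rest on the theorem $\mathrm{MIP}^*=\mathrm{RE}$.
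\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A {\it large deviation principle} consists of two estimates. The upper bound usually comes from an exponential Chebyshev inequality, and proposes a price for each rare event. The lower bound requires a way of producing the event at that price. For the eigenvalues of a Gaussian matrix whose law is invariant under conjugation, both estimates can be read off the joint density. No such density is available once the variances of the entries are unequal. Stochastic calculus still gives an upper bound, and the question is whether the price it proposes is the true one.

This paper answers that question in the negative. For $\beta\in\{1,2\}$, let $H_N$ have density proportional to $\exp(-\beta N\Tr(H^2)/4)$ on the $N\times N$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrices. A {\bf profile} is a symmetric function $\psi$ on $(0,1]^2$ lying between two positive constants. Set
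\begin{equation}\label{eq.defX}
 X_N(i,j):=\sqrt{\psi(i/N,j/N)}\,H_N(i,j)\,,\quad 1\le i,j\le N\,.
\end{equation}
We write $\esd(A)$ for the uniform distribution on the eigenvalues of a self-adjoint matrix $A$, counted with multiplicity. Our subject is the probability, on the scale $e^{-N^2}$, that $\esd(X_N)$ falls in a given open set.

The results are stated in Section \ref{sec:result}. Subsection \ref{subsec:bound} recalls the known upper bound and contains the main result, Theorem \ref{t1}, which says that the bound is not attained. Subsection \ref{subsec:comp} shows that even the order of magnitude of the rate is undecidable, and Subsection \ref{subsec:stat} treats matrices with stationary entries. A corollary and an example follow in Section \ref{sec:example}, and the proofs are in Section \ref{sec:proof}.

For constant $\psi$, the large deviation principle is due to \cite{BAG}. The dynamical upper bound of \cite{CDG} was matched by a lower bound in \cite{GZ}, where a deterministic matrix may also be added. For general $\psi$, the limit of $\esd(X_N)$ was described by \cite{Shl}, and the upper bound was proved by \cite{G02}, who calls $X_N$ a Gaussian band matrix. To our knowledge, the corresponding lower bound has remained open since then; see \cite{G22} for a survey of the area. The largest eigenvalue, which deviates at speed $N$, is much better understood. Variational formulas for its rate are given by \cite{Hus} and \cite{DGH} for variance profiles, and by \cite{GHR} for polynomials in Gaussian matrices.

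The closest earlier result concerns the {\it joint} law of several GUE matrices. \cite{BCG} proved an upper bound for it. The refutation of Connes' embedding problem by \cite{JNVWY} is known to imply that such a bound is not sharp, because some joint laws of finite action cannot be approximated by matrices; see the discussion of free entropy in \cite{JP}. This does not decide the matter for the spectrum of one matrix. Every probability measure on $\bbr$ is a limit of $\esd$s, and the bound for an $\esd$ is an infimum over all the joint laws compatible with it. We show that a choice of variances alone can make this infimum smaller than anything that matrices achieve.

We do not decide whether a large deviation principle holds with some other rate function. All the results below are stated in terms of upper and lower limits, and hold either way.

\section{The results}\label{sec:result}

The probability measures on $\bbr$ are equipped with the L\'evy distance $L$. For a Borel set $O$ of such measures, define
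\begin{align*}
 \lR(O)&:=-\limsup_{N\to\infty}N^{-2}\log\Prob(\esd(X_N)\in O)\,,\\
 \uR(O)&:=-\liminf_{N\to\infty}N^{-2}\log\Prob(\esd(X_N)\in O)\,,
\end{align*}
so that $\lR\le\uR$. A {\bf step profile} with $m$ steps takes a constant value $\psi_{uv}$ on $I_u\times I_v$, where $I_u:=((u-1)/m,u/m]$ and $1\le u,v\le m$. It is called positive definite if the matrix $(\psi_{uv})$ is so.

\subsection{The upper bound}\label{subsec:bound}
In this subsection, $\beta=2$ and $\psi$ is a step profile. We first recall the rate function of \cite{G02} in this case.

Let $\mathcal F$ be the $*$-algebra generated by mutually orthogonal projections $p_1,\ldots,p_m$ with sum $1$, and the resolvents $g_z=(z-x)^{-1}$, $z\in\bbc\setminus\bbr$, of a self-adjoint indeterminate $x$. Let $\partial:\mathcal F\to\mathcal F\otimes\mathcal F$ be the derivation with $\partial p_u=0$ and $\partial g_z=g_z\otimes g_z$. If $\partial F=\sum F'\otimes F''$, then the cyclic derivative of $F$ is $DF:=\sum F''F'$. For a tracial state $\phi$ on $\mathcal F$, put
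\begin{align*}
 \mathcal L_\phi(F)&:=\frac12\sum_{u,v}\psi_{uv}\,(\phi\otimes\phi)\bigl((p_u\otimes p_v)\,\partial DF\bigr)\,,\\
 \Gamma_\phi(F)&:=\frac12\sum_{u,v}\psi_{uv}\,\phi(p_u\,DF\,p_v\,DF)\,.
\end{align*}
These terms come from the drift and the bracket in It\^o's formula, when $H_N$ in \eqref{eq.defX} is replaced by a Hermitian Brownian motion. Consider continuous paths $(\phi_s:0\le s\le1)$ of tracial states with $\phi_s(p_u)=1/m$, and with $x=0$ under $\phi_0$. The action of such a path is
\begin{equation}\label{eq.action}
 \sup\left\{\phi_{s_2}(F_{s_2})-\phi_{s_1}(F_{s_1})-\int_{s_1}^{s_2}\left[\phi_s(\dot F_s)+\mathcal L_{\phi_s}(F_s)+\Gamma_{\phi_s}(F_s)\right]ds\right\}.
\end{equation}
Here the supremum is over $0\le s_1\le s_2\le1$ and over self-adjoint finite linear combinations $F_s$ of elements of $\mathcal F$ with coefficients that are $C^1$ in $s$. Let $J_\psi(\nu)$ be the infimum of the action over the paths for which $x$ has law $\nu$ under $\phi_1$. Guionnet's bound is
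\[
 \lR(C)\ge\inf_{\nu\in C}J_\psi(\nu)\quad\text{for all closed }C\,.
\]
It is formulated for variances of the form $\int\sigma_\omega(i)\sigma_\omega(j)\,p(d\omega)$, a class which contains the positive definite step profiles. The matching lower bound would be $\uR(O)\le J_\psi(\nu)$ for all open $O$ and $\nu\in O$.

\begin{theorem}\label{t1}
For every $\vep>0$, there exist a positive definite step profile $\psi$ with $1-\vep\le\psi\le1$, an open set $O$ and a compactly supported $\nu\in O$ such that
\[
 J_\psi(\nu)<\lR(O)\,.
\]
In particular, $\esd(X_N)$ does not satisfy the large deviation principle with rate function $J_\psi$.
\end{theorem}

\begin{remark}
The estimate on $J_\psi(\nu)$ comes from a single path, formed by the laws of a norm continuous family of bounded operators. Hence the result is not affected by the regularity that one imposes on the states in the definition of $J_\psi$.
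\end{remark}

One may still hope that $J_\psi$, whose definition makes sense for every step profile, has the right order of magnitude. Call a step profile {\bf balanced} if it takes two rational values and $m^{-1}\sum_v\psi_{uv}=1$ for all $u$. In this case $X_N$ is a generalized Wigner matrix, and $\esd(X_N)$ converges to the semicircle law.

\begin{theorem}\label{t2}
For every integer $K\ge1$, there exist a balanced profile $\psi$, an open set $O$ and a compactly supported $\nu\in O$ such that
\[
 \lR(O)\ge K\max\{J_\psi(\nu),1\}\,.
\]
\end{theorem}

\subsection{Computability of the rate}\label{subsec:comp}
The next result shows that the difficulty is not specific to $J_\psi$. For a probability measure $\mu$ and $\rho,t>0$, let $O(\mu,\rho,t)$ be the set of those $\nu$ whose image under $x\mapsto x/t$ is at L\'evy distance less than $\rho$ from $\mu$. This open set is called a {\bf rational ball} if $\rho$ and $t$ are rational, and $\mu$ consists of finitely many atoms with rational locations and masses. Turing machines are always run on the empty input.

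\begin{theorem}\label{t3}
Let $\beta\in\{1,2\}$. There is an algorithm which, given a Turing machine $T$ and an integer $K\ge1$, produces a balanced profile, a rational ball $O$ and a rational number $r\ge1$ such that
\[
 \uR(O)\le r\ \text{ if $T$ halts},\qquad \lR(O)\ge Kr\ \text{ if $T$ does not halt}.
\]
\end{theorem}

\subsection{Stationary entries}\label{subsec:stat}
The profile in Theorem \ref{t3} varies with the machine. Undecidability also occurs within one fixed model, which may be taken to have identically distributed and weakly correlated input variables.

Let $f$ be a positive continuous function on $(\bbr/\bbz)^2$ satisfying
\begin{equation}\label{eq.sym}
 f(x,y)=f(y,x)=f(-x,y)\,.
\end{equation}
Let $(Y_{i,j}:i,j\in\bbz)$ be a centered real stationary Gaussian field with
\[
 \E(Y_{0,0}Y_{k,l})=\int_{[0,1]^2}\cos\bigl(2\pi(kx+ly)\bigr)f(x,y)\,dx\,dy\,,
\]
and set $W_N(i,j):=(Y_{i,j}+Y_{j,i})/\sqrt{2N}$ for $1\le i,j\le N$. For $f\equiv1$ this is the GOE. Define $\lR_W$ and $\uR_W$ as before, with $W_N$ in place of $X_N$. Fix an effective enumeration $T_1,T_2,\ldots$ of all Turing machines.

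\begin{theorem}\label{t4}
For every $\vep>0$, there exist a computable $C^\infty$ function $f$ satisfying \eqref{eq.sym} and $1-\vep\le f\le1$, and computable sequences of rational balls $O_j$ and rational numbers $r_j$, such that
\[
 \uR_W(O_j)\le r_j\ \text{ if $T_j$ halts},\qquad \lR_W(O_j)\ge r_j+1\ \text{ if $T_j$ does not halt}.
\]
The same holds for $X_N$ with $\beta=1$ and $\psi=f$.
\end{theorem}

\begin{remark}
The correlations of this field are computable, and decay faster than any power.
\end{remark}

\section{A corollary and an example}\label{sec:example}

\begin{corollary}\label{cor}
1. For no $K\ge1$ is there an algorithm which, given a balanced profile and a rational ball $O$, returns a rational number in $[K^{-1}\lR(O)-1,\,K\uR(O)+1]$.\\
2. For the field of Theorem \ref{t4}, the set of pairs $(O,r)$, with $O$ a rational ball and $r<\lR_W(O)$ a rational number, is not recursively enumerable.
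\end{corollary}

\begin{proof}
Apply Theorem \ref{t3} with an integer larger than $4K^2$ in place of $K$. An algorithm as in the first claim returns at most $2Kr$ if $T$ halts, and at least $3Kr$ otherwise. It would therefore decide the halting problem. For the second claim, $r_j+1/2<\lR_W(O_j)$ holds exactly when $T_j$ does not halt, and the set of such $j$ is not recursively enumerable.
\end{proof}

The second claim says that no effectively generated family of large deviation upper bounds is sharp for this field. The following example shows how a graph enters the rate, in a case where the answer is explicit.

\begin{example}\label{ex1}
Take a graph on $m\ge2$ vertices which can be partitioned into $q$ cliques and has an independent set of size $q$. Let $\psi_{uv}=1/(q+1)$ if $u$ and $v$ are equal or adjacent, and $\psi_{uv}=1$ otherwise. Let $\mu=(1-m^{-1})\delta_0+m^{-1}\delta_1$. In the language of Definition \ref{def.graph} below, the indicator of the independent set is a $q$-packing, and the graph is $1/q$-dense by the Cauchy--Schwarz inequality over the cliques. Lemmas \ref{l.prob}, \ref{l.round} and \ref{l.proj} then give
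\[
 \lim_{\rho\downarrow0}\liminf_{t\to\infty}\frac{\lR(O(\mu,\rho,t))}{t^2}
 =\lim_{\rho\downarrow0}\limsup_{t\to\infty}\frac{\uR(O(\mu,\rho,t))}{t^2}=\frac\beta{2m}\,.
\]
Thus, an optimal way of creating $N/m$ eigenvalues near $t$ is to spread their eigenvectors evenly over the blocks of a largest independent set.
\end{example}

\section{Proofs}\label{sec:proof}

\subsection{Proofs of Theorems \ref{t1}--\ref{t3}}
We outline the argument first. For large $t$, the rate of $O(\mu,\rho,t)$ is about $\beta t^2/4$ times the least Cameron--Martin energy of a matrix with $\esd$ near $\mu$. The function $J_\psi$ is bounded above by the same expression, but with operators from any tracial von Neumann algebra allowed. When $\mu$ has two atoms, both are minimization problems over projections. A profile built from a graph turns them into an operator version of the quadratic program of \cite{MS} for the independence number. Graphs coming from nonlocal games then separate the two minima. Finally, the profile is made positive definite by superposing the graph on a Cauchy matrix, for which all the relevant operators have the same energy.

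A tracial algebra means a von Neumann algebra with a faithful normal tracial state $\tau$, and $\|A\|_2^2:=\tau(A^*A)$. For $N\times N$ matrices, $\tau=N^{-1}\Tr$. The {\bf energy} of a self-adjoint $N\times N$ matrix is
\[
 \en(A):=\frac1N\sum_{i,j=1}^N\frac{|A(i,j)|^2}{\psi(i/N,j/N)}\,.
\]
If $\psi$ is a step profile and $p_u$ is the projection onto the coordinates $i$ with $i/N\in I_u$, then
\begin{equation}\label{eq.energy}
 \en(A)=\sum_{u,v}c_{uv}\|p_uAp_v\|_2^2\,,\qquad c_{uv}:=1/\psi_{uv}\,.
\end{equation}
We use \eqref{eq.energy} as the definition of $\en$ for any projections $p_u$ with sum $1$ in any tracial algebra.

The following inequalities are Corollary A.41 and Theorem A.43 of \cite{BS}.

\begin{fact}\label{f.levy}
For self-adjoint $N\times N$ matrices $A$ and $B$,
\[
 L(\esd(A),\esd(B))\le\min\left\{\|A-B\|_2^{2/3},\,N^{-1}\rank(A-B)\right\}.
\]
\end{fact}

With respect to $\|\cdot\|_2$, the matrix $H_N$ is $\sqrt{2/\beta}\,N^{-1}$ times a standard Gaussian vector, and $\E\|H_N\|_2^2\le1+1/N$. Hence, by Gaussian concentration,
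\begin{equation}\label{eq.conc}
 \limsup_{N\to\infty}N^{-2}\log\Prob(\|H_N\|_2\ge s)\le-\frac\beta4(s-1)^2\,,\quad s\ge1\,.
\end{equation}

\begin{lemma}\label{l.prob}
Let $\psi$ be a profile, $O=O(\mu,\rho,t)$ and $e>0$.\\
1. Suppose that $t^2e\ge1$ and that, for all large $N$, every self-adjoint $N\times N$ matrix $A$ with $L(\esd(A),\mu)<\rho$ has $\en(A)\ge e$. Then $\lR(O)\ge\frac\beta4(t\sqrt e-1)^2$.\\
2. Suppose that $t^2\ge32\|\psi\|_\infty\rho^{-3}$, and that there are real symmetric $N\times N$ matrices $A_N$ with $\esd(A_N)\to\mu$ and $\limsup_N\en(A_N)\le e$. Then $\uR(O)\le\frac\beta4t^2e$.
\end{lemma}

\begin{proof}
In the first case, $\esd(X_N)\in O$ implies $\|H_N\|_2^2=\en(X_N)\ge t^2e$ for large $N$, and \eqref{eq.conc} applies.

In the second case, let $C:=\{B:\|B\|_2^2\le4\|\psi\|_\infty\}$. By Markov's inequality, $\Prob(X_N\in C)\ge1/2$. If $X_N\in tA_N+C$, then Fact \ref{f.levy} gives $L(\esd(X_N/t),\esd(A_N))\le\rho/2$, and so $\esd(X_N)\in O$ once $N$ is large. The density of $X_N$ is proportional to $\exp(-\beta N^2\en(\cdot)/4)$, and $C=-C$. Averaging this density over the two points $tA_N\pm B$ and using $\cosh\ge1$, we get
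\[
 \Prob(X_N\in tA_N+C)\ge\exp\left(-\beta N^2t^2\en(A_N)/4\right)\Prob(X_N\in C)\,.
\]
The claim follows.
\end{proof}

A weak neighborhood permits a small fraction of arbitrarily large eigenvalues. The next lemma shows that these cannot lower the energy appreciably.

\begin{lemma}\label{l.round}
Let $p_1,\ldots,p_m$ be projection matrices with sum $1$, and let $\en$ be as in \eqref{eq.energy} with $0<\kappa\le c_{uv}=c_{vu}\le C$. Let $\mu=(1-\alpha)\delta_b+\alpha\delta_1$ with $b\in\{0,-1\}$ and $0<\alpha<1$. If $A$ is self-adjoint and $L(\esd(A),\mu)<\rho\le1/4$, then there is a projection matrix $\Pi$ such that
\[
 |\tau(\Pi)-\alpha|\le\rho\,,\qquad \en(A)\ge\en\bigl(\Pi+b(1-\Pi)\bigr)-6m^2C^2\kappa^{-1}\rho\,.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the spectral projection of $A$ for $(1/2,\infty)$, and set $A_0:=\Pi+b(1-\Pi)$ and $B:=A-A_0$. The definition of $L$ gives $|\tau(\Pi)-\alpha|\le\rho$. It also shows that $\esd(A)$ puts mass at least $1-\alpha-2\rho$ on $[b-\rho,b+\rho]$, and at least $\alpha-2\rho$ on $[1-\rho,1+\rho]$. Hence at most a fraction $4\rho$ of the eigenvalues of $B$ exceed $\rho$ in modulus, and by the Cauchy--Schwarz inequality,
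\[
 \tau(|B|)\le\rho+2\sqrt\rho\,\|B\|_2\,.
\]
The matrix $Z:=\sum_{u,v}c_{uv}p_uA_0p_v$ consists of $m\times m$ blocks of operator norm at most $C$, so that $\|Z\|\le mC$. Therefore,
\begin{align*}
 \en(A)-\en(A_0)&=2\tau(ZB)+\en(B)\\
 &\ge-2mC\rho-4mC\sqrt\rho\,\|B\|_2+\kappa\|B\|_2^2\\
 &\ge-2mC\rho-4m^2C^2\kappa^{-1}\rho\,.
\end{align*}
Since $mC/\kappa\ge1$, the lemma is proved.
\end{proof}

We now bound $J_\psi$. The tool is the free integration by parts formula; see \cite{Voi}.

\begin{fact}\label{f.stein}
Let $\sigma$ be a standard semicircular element which is free from an algebra $\cM$. For $a_0,\ldots,a_k\in\cM$,
\[
 \tau(\sigma\, a_0\sigma a_1\cdots\sigma a_k)=\sum_{l=1}^k\tau(a_0\sigma\cdots\sigma a_{l-1})\,\tau(a_l\sigma\cdots\sigma a_k)\,.
\]
\end{fact}

\begin{lemma}\label{l.action}
Let $\psi$ be a step profile. Let $\cM$ be a tracial algebra containing projections $p_1,\ldots,p_m$ of trace $1/m$ with sum $1$, and a self-adjoint element $a$ with law $\mu$. Then for every $\rho>0$ and all large $t$, there is a compactly supported $\nu\in O(\mu,\rho,t)$ with
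\[
 J_\psi(\nu)\le t^2\en(a)/2\,.
\]
\end{lemma}

\begin{proof}
By passing to a free product, take $\sigma$ as in Fact \ref{f.stein}. Define
\[
 S:=\sum_{u,v}\sqrt{\psi_{uv}}\,p_u\sigma p_v\,,\qquad x_s:=\sqrt s\,S+sta\,,\qquad\phi_s(F):=\tau(F(x_s))\,.
\]
Let $\nu$ be the law of $x_1$. As $x_1/t\to a$ in norm, $\nu\in O(\mu,\rho,t)$ for large $t$.

Let $G$ be a polynomial in $x,p_1,\ldots,p_m$, and write $\partial G=\sum G'\otimes G''$, where $\partial x=1\otimes1$. With all polynomials evaluated at $x_s$, Fact \ref{f.stein} gives
\begin{align}
 \tau(SG)&=\sum_{u,v}\sqrt{\psi_{uv}}\,\tau(\sigma p_vGp_u)\nonumber\\
 &=\sqrt s\sum_{u,v,u',v'}\sqrt{\psi_{uv}\psi_{u'v'}}\sum\tau(p_vG'p_{u'})\,\tau(p_{v'}G''p_u)\nonumber\\
 &=\sqrt s\sum_{u,v}\psi_{uv}\sum\tau(p_vG')\,\tau(p_uG'')\,,\label{eq.ibp}
\end{align}
because only $u'=v$ and $v'=u$ contribute. By the Neumann series, \eqref{eq.ibp} extends to products of the $p_u$ and resolvents $g_z$ with $|z|$ large. By analytic continuation in each $z$, it then holds for all $G\in\mathcal F$.

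Now take $F_s$ as in \eqref{eq.action}, and put $G_s:=DF_s(x_s)$, which is self-adjoint. The chain rule and \eqref{eq.ibp} show that for $0<s\le1$,
\begin{align*}
 \frac d{ds}\phi_s(F_s)&=\phi_s(\dot F_s)+\tau\left(G_s\left[\frac S{2\sqrt s}+ta\right]\right)\\
 &=\phi_s(\dot F_s)+\mathcal L_{\phi_s}(F_s)+t\tau(G_sa)\,.
\end{align*}
Thus the quantity in braces in \eqref{eq.action} is the integral over $[s_1,s_2]$ of
\[
 \sum_{u,v}\left[t\operatorname{Re}\tau\bigl((p_uG_sp_v)^*p_uap_v\bigr)-\frac{\psi_{uv}}2\|p_uG_sp_v\|_2^2\right]\le\sum_{u,v}\frac{t^2\|p_uap_v\|_2^2}{2\psi_{uv}}\,.
\]
The right hand side equals $t^2\en(a)/2$, which therefore bounds the action of the path.
\end{proof}

It remains to construct suitable graphs. For vertices $u$ and $v$ of a finite simple graph, write $u\simeq v$ if they are equal or adjacent. Sums over $u\simeq v$ run over ordered pairs.

\begin{defn}\label{def.graph}
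Let $q$ be a positive integer. A {\bf $q$-packing} of a graph in a $*$-algebra is a family of projections $P_u$, indexed by the vertices, such that $\sum_uP_u=q\cdot1$ and $P_uP_v=0$ for adjacent $u,v$. The graph is {\bf $\lambda$-dense} if
\[
 \sum_{u\simeq v}\Tr(A_uA_v)\ge\lambda\Tr\Bigl[\Bigl(\sum_uA_u\Bigr)^2\Bigr]
\]
for all families of positive semidefinite complex matrices $A_u$ of a common size.
\end{defn}

Each term on the left is non-negative, and taking only one $A_u$ non-zero shows that necessarily $\lambda\le1$. Programs of this kind are studied by \cite{LP}. Given projections $p_u$ with sum $1$, indexed by the vertices, define
\[
 Q(A):=\sum_{u\simeq v}\|p_uAp_v\|_2^2\,.
\]

\begin{lemma}\label{l.proj}
Consider a graph on $m$ vertices.\\
1. If it is $\lambda$-dense and the $p_u$ are matrices, then $Q(\Pi)\ge\lambda\tau(\Pi)$ for every projection matrix $\Pi$.\\
2. If it has a $q$-packing in a tracial algebra $\cM$, and the $p_u$ are the diagonal matrix units of $M_m(\cM)$, then there is a projection $\Pi\in M_m(\cM)$ with $\tau(\Pi)=1/m$ and $Q(\Pi)=1/(mq)$.\\
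3. Suppose that it has a $q$-packing by real matrices. For each $N$, let the $p_u$ project onto the classes of a partition of $\{1,\ldots,N\}$, and in each class mark at least $\alpha N-1$ coordinates, where $\alpha>0$. Then there are real projections $\Pi_N$, supported on the marked coordinates, with $\tau(\Pi_N)\to\alpha$ and $Q(\Pi_N)\to\alpha/q$.
\end{lemma}

\begin{proof}
For the first claim take $A_u:=\Pi p_u\Pi$. Then $\sum_uA_u=\Pi$ and $\tau(A_uA_v)=\|p_u\Pi p_v\|_2^2$.

For the second, let $\Pi$ have $(u,v)$-th entry $P_uP_v/q$. It is self-adjoint, and $\Pi^2=\Pi$ because $\sum_wP_w=q$. Its entries vanish at adjacent pairs, and its diagonal entries are $P_u/q$. The two values follow from $\sum_u\tau(P_u)=q$.

For the third, let the $P_u$ be $d\times d$. Apply the same construction to $P_u\otimes I_k$ with $k=\lfloor(\alpha N-1)/d\rfloor$, place the result on $dk$ marked coordinates of each class, and extend it by zero. Then $\tau(\Pi_N)=dk/N$ and $Q(\Pi_N)=dk/(qN)$.
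\end{proof}

By a {\bf game} we mean disjoint finite sets $\mathcal X$ and $\mathcal Y$ of questions, a finite set $\mathcal A$ of answers, and a set $\Lambda\subset\mathcal X\times\mathcal A\times\mathcal Y\times\mathcal A$ of losing outcomes. A {\bf perfect strategy} in a $*$-algebra is a family of projections $P^x_a$, $x\in\mathcal X\cup\mathcal Y$, $a\in\mathcal A$, such that $\sum_aP^x_a=1$ for all $x$, and $P^x_aP^y_b=0$ for $(x,a,y,b)\in\Lambda$. The game is {\bf hard} if
\begin{equation}\label{eq.hard}
 \sum_{(x,a,y,b)\in\Lambda}\langle\xi,(M^x_a\otimes M^y_b)\xi\rangle\ge\frac12
\end{equation}
for every $d$, every unit vector $\xi\in\bbc^d\otimes\bbc^d$, and all positive semidefinite $d\times d$ matrices $M^x_a$ with $\sum_aM^x_a=1$ for each $x\in\mathcal X\cup\mathcal Y$. We use $\mathrm{MIP}^*=\mathrm{RE}$ in the following form; see \citet[Section 12]{JNVWY}.

\begin{fact}\label{f.mip}
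There is an algorithm which assigns a game to each Turing machine $T$. If $T$ halts, then the game has a perfect strategy in a matrix algebra. If $T$ does not halt, then the game is hard.
\end{fact}

In the terminology of that paper, $\Lambda$ consists of the rejected outcomes whose questions have positive probability, so an entangled value of at most $1/2$ implies \eqref{eq.hard}. In the halting case, the value $1$ is attained there by a finite dimensional strategy which is projective and consistent. Its restriction to the support of the shared state is a perfect strategy in our sense.

The next statement is a standard consequence, obtained by the method of \cite{NPA}. It is derived from Fact \ref{f.mip} in the Appendix.

\begin{fact}\label{f.sep}
Some hard game has a perfect strategy in a tracial algebra.
\end{fact}

The graph in the first step of the next proof is a version of the game graph of \cite{MRV}. A robust analysis of that graph, for independent set games, is given by \cite{MSSV}. Here we need an inequality for arbitrary positive matrices, in a form which is multiplicative.

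\begin{prop}\label{p.graph}
From a game and an integer $K\ge1$, one can compute a graph and an integer $q$ with the following properties.\\
1. For every vertex $u$, exactly half of the vertices $v$ satisfy $u\simeq v$.\\
2. If the game has a perfect strategy in a tracial algebra, then the graph has a $q$-packing in a tracial algebra. If the strategy consists of matrices, then there is a $q$-packing by real matrices.\\
3. If the game is hard, then the graph is $K/q$-dense.
\end{prop}

\begin{proof}
{\it Step 1: a small gap.} Let the vertex set be $(\mathcal X\cup\mathcal Y)\times\mathcal A$, and let $n$ be its cardinality. Join distinct vertices having the same question, and join $(x,a)$ to $(y,b)$ when $(x,a,y,b)\in\Lambda$. A perfect strategy is then a $q_0$-packing, where $q_0:=\#\mathcal X+\#\mathcal Y$. We claim that if the game is hard, then this graph is $(q_0+\gamma)/q_0^2$-dense, where $\gamma:=(20n^2)^{-4}$.

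Let $|\cdot|_p$ denote the unnormalized Schatten norms. Given $A_{xa}\ge0$, not all zero, put $B_x:=\sum_aA_{xa}$ and $B:=q_0^{-1}\sum_xB_x$, and normalize so that $|B|_2=1$. Then $\Tr[(\sum A_{xa})^2]=q_0^2$, while
\[
 \sum_{u\simeq v}\Tr(A_uA_v)=q_0+\sum_x|B_x-B|_2^2+2\sum_\Lambda\Tr(A_{xa}A_{yb})\,.
\]
Suppose that this is less than $q_0+\gamma$. Then $|B_x-B|_2\le\gamma^{1/2}$ and $|B_x|_2\le2$ for all $x$, and the sum over $\Lambda$ is less than $\gamma/2$.

Write $A_{xa}=B_x^{1/2}M^x_aB_x^{1/2}$ with $M^x_a\ge0$ and $\sum_aM^x_a=1$. To do so, conjugate by $B_x^{-1/2}$ on the range of $B_x$, and assign the kernel of $B_x$ to one answer. Set $\tilde A_{xa}:=B^{1/2}M^x_aB^{1/2}$. Ando's inequality \citep[Theorem X.1.3]{Bha} gives
\[
 |B_x^{1/2}-B^{1/2}|_4\le|B_x-B|_2^{1/2}\le\gamma^{1/4}\,.
\]
By H\"older's inequality, $|A_{xa}|_2\le2$, $|\tilde A_{xa}|_2\le1$ and $|A_{xa}-\tilde A_{xa}|_2\le3\gamma^{1/4}$. Consequently,
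\[
 \sum_\Lambda\Tr(\tilde A_{xa}\tilde A_{yb})<\frac\gamma2+9n^2\gamma^{1/4}\le\frac12\,.
\]
On the other hand, $\xi:=\sum_{i,j}B(i,j)\,e_i\otimes e_j$ is a unit vector, and
\[
 \Tr(\tilde A_{xa}\tilde A_{yb})=\Tr(BM^x_aBM^y_b)=\langle\xi,(M^x_a\otimes(M^y_b)^{\sf T})\xi\rangle\,.
\]
This contradicts \eqref{eq.hard}, applied with the matrices for the questions in $\mathcal Y$ transposed. The claim follows.

{\it Step 2: amplification.} As for the ordinary independence number, we use the lexicographic product of two graphs. In it, $(u,u')\simeq(v,v')$ if either $u$ and $v$ are adjacent, or $u=v$ and $u'\simeq v'$. The tensor product of a $q$-packing and a $q'$-packing is a $qq'$-packing of the product. Suppose that the factors are $\lambda$-dense and $\lambda'$-dense respectively, and put $B_u:=\sum_{u'}A_{uu'}$. Since $\lambda'\le1$,
\begin{align*}
 \sum_{(u,u')\simeq(v,v')}\Tr(A_{uu'}A_{vv'})&\ge\sum_{u\simeq v,\,u\ne v}\Tr(B_uB_v)+\lambda'\sum_u\Tr(B_u^2)\\
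 &\ge\lambda\lambda'\Tr\Bigl[\Bigl(\sum_uB_u\Bigr)^2\Bigr]\,,
\end{align*}
so the product is $\lambda\lambda'$-dense. Choose $k$ with $(1+\gamma/q_0)^k\ge2K$, take the $k$-th power of the graph of Step 1, and set $q:=q_0^k$. This graph is $2K/q$-dense if the game is hard.

{\it Step 3: regularity.} Take two copies of the graph of Step 2, and join $u$ in the first copy to $v$ in the second exactly when $u\not\simeq v$ in the original graph. Property 1 is then clear. A packing extends by zero to the second copy, and complex matrices become real on identifying $\bbc^d$ with $\bbr^{2d}$. This gives property 2. If the game is hard, let $B'$ and $B''$ be the sums of the matrices over the two copies. Dropping the edges between the copies leaves at least
\[
 \frac{2K}q\left(|B'|_2^2+|B''|_2^2\right)\ge\frac Kq|B'+B''|_2^2\,,
\]
which is property 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
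Apply Proposition \ref{p.graph} with $K=2$ to the game of Fact \ref{f.sep}. This gives a graph on $\{1,\ldots,m\}$ which is $2/q$-dense and has a $q$-packing in a tracial algebra. Let
\[
 b_u:=\frac12+\frac{\vep u}{3m}\,,\qquad\psi_{uv}:=\frac1{b_u+b_v+\theta\one(u\simeq v)}\,.
\]
For $\theta=0$, this is the Gram matrix of the linearly independent functions $s\mapsto e^{-b_us}$ in $L^2(0,\infty)$, and hence it is positive definite. Fix $\theta\in(0,\vep/3]$ so small that it remains positive definite. Clearly, $1-\vep\le\psi\le1$.

Let $\Pi$ be a projection in a tracial algebra containing the $p_u$, and let $a:=2\Pi-1$. Since $a^2=1$, we have $\sum_v\|p_uap_v\|_2^2=\tau(p_u)$. Expanding the diagonal blocks gives $Q(a)=1-4\tau(\Pi)+4Q(\Pi)$. Therefore,
\begin{equation}\label{eq.cauchy}
 \en(2\Pi-1)=2\sum_ub_u\tau(p_u)+\theta\bigl[1-4\tau(\Pi)+4Q(\Pi)\bigr]\,.
\end{equation}
For the projection of Lemma \ref{l.proj}(2), the law of $a$ is $\mu:=(1-m^{-1})\delta_{-1}+m^{-1}\delta_1$, and its energy is
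\[
 e:=\frac2m\sum_ub_u+\theta\left[1-\frac4m+\frac4{mq}\right].
\]

Now let $A$ be a Hermitian $N\times N$ matrix with $L(\esd(A),\mu)<\rho\le1/4$, and let $\Pi$ be given by Lemma \ref{l.round}. Then $|\tau(\Pi)-1/m|\le\rho$, and $Q(\Pi)\ge2\tau(\Pi)/q$ by Lemma \ref{l.proj}(1). Also, $|\tau(p_u)-1/m|\le1/N$. Hence Lemma \ref{l.round} and \eqref{eq.cauchy} yield
\[
 \en(A)\ge e+\frac{4\theta}{mq}-C_0\left(\rho+N^{-1}\right),
\]
with $C_0$ independent of $A$, $N$ and $\rho$. Fix $\rho$ so small that the right hand side is at least $e':=e+2\theta/(mq)$ for large $N$. By Lemmas \ref{l.action} and \ref{l.prob}(1), for all large $t$ there is a compactly supported $\nu\in O:=O(\mu,\rho,t)$ such that
\[
 J_\psi(\nu)\le\frac{t^2e}2<\frac12\left(t\sqrt{e'}-1\right)^2\le\lR(O)\,.\qedhere
\]
\end{proof}

\begin{proof}[Proofs of Theorems \ref{t2} and \ref{t3}]
Given a game, apply Proposition \ref{p.graph} with $16K$ in place of $K$, and let $m$ be the number of vertices. Define
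\[
 \kappa:=\frac{q+2}{2q+2}\,,\qquad\frac1{\psi_{uv}}:=\kappa\bigl(1+q\one(u\simeq v)\bigr)\,.
\]
By property 1, each row of $\psi$ has average $(2\kappa)^{-1}(1+(q+1)^{-1})=1$, so $\psi$ is balanced. For any projection $\Pi$,
\begin{equation}\label{eq.two}
 \en(\Pi)=\kappa\bigl[\tau(\Pi)+qQ(\Pi)\bigr]\,.
\end{equation}
Put $\mu:=(1-m^{-1})\delta_0+m^{-1}\delta_1$ and $e:=2\kappa/m$. Compute a rational $\rho\in(0,1/4]$ with
\[
 \bigl[16K+6m^2(q+1)^2\bigr]\kappa\rho\le4Ke\,.
\]
Let $t$ be any integer with $t>0$, $t^2e\ge4$ and $t^2\ge32\|\psi\|_\infty\rho^{-3}$. Set $O:=O(\mu,\rho,t)$ and $r:=\beta t^2e/4\ge1$.

Suppose that the game is hard. If $L(\esd(A),\mu)<\rho$, then Lemmas \ref{l.round} and \ref{l.proj}(1), together with \eqref{eq.two}, give
\[
 \en(A)\ge16K\kappa\left(m^{-1}-\rho\right)-6m^2(q+1)^2\kappa\rho\ge4Ke\,.
\]
By Lemma \ref{l.prob}(1),
\begin{equation}\label{eq.sound}
 \lR(O)\ge\frac\beta4\left(2t\sqrt{Ke}-1\right)^2\ge Kr\,.
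\end{equation}

Suppose instead that the game has a perfect strategy in a matrix algebra. Lemma \ref{l.proj}(3) with $\alpha=1/m$ provides real projections $\Pi_N$ with $\esd(\Pi_N)\to\mu$ and, by \eqref{eq.two}, $\en(\Pi_N)\to e$. Hence $\uR(O)\le r$ by Lemma \ref{l.prob}(2). In view of Fact \ref{f.mip}, Theorem \ref{t3} is proved.

For Theorem \ref{t2}, take $\beta=2$ and the game of Fact \ref{f.sep}, so that \eqref{eq.sound} holds. The projection of Lemma \ref{l.proj}(2) has law $\mu$ and energy $e$. If $t$ is large enough, then Lemma \ref{l.action} gives a compactly supported $\nu\in O$ with $J_\psi(\nu)\le t^2e/2=r$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{t4}}
The first task is to pass from stationary entries to independent ones. \cite{CHS} determine the limit of $\esd(W_N)$ by writing the field as a moving average, truncating it, and controlling the errors through Fact \ref{f.levy}. We show that for continuous $f$, the errors in that scheme are negligible even on the scale $e^{-N^2}$. The passage from a spectral density to a variance profile by a Fourier transform also appears in \cite{AZ} and \cite{AEK}.

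\begin{prop}\label{p.stat}
Let $f$ be positive and continuous, and satisfy \eqref{eq.sym}. Then $W_N$ can be coupled with the matrix $X_N$ of \eqref{eq.defX}, with $\beta=1$ and $\psi=f$, so that for all $\delta>0$,
\[
 \lim_{N\to\infty}N^{-2}\log\Prob\bigl(L(\esd(W_N),\esd(X_N))>3\delta\bigr)=-\infty\,.
\]
\end{prop}

\begin{proof}
Let $(U_{i,j}:i,j\in\bbz)$ be independent standard normal variables. For a real continuous $g$ satisfying \eqref{eq.sym}, the Fourier coefficients $\hat g_{k,l}$ are real and even in each index. By Parseval's identity, the field
\begin{equation}\label{eq.ma}
 Y^g_{i,j}:=\sum_{k,l\in\bbz}\hat g_{k,l}\,U_{i-k,j-l}
\end{equation}
is stationary with spectral density $g^2$. Let $W^g_N$ be the corresponding symmetric matrix. We may assume that $W_N=W_N^{\sqrt f}$.

Let $U_N:=(U_{i,j})_{1\le i,j\le N}$, and let $\Phi$ be the symmetric orthogonal matrix
\[
 \Phi(j,k):=N^{-1/2}\bigl[\cos(2\pi jk/N)+\sin(2\pi jk/N)\bigr]\,.
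\]
Then $H_N:=\Phi(U_N+U_N^{\sf T})\Phi/\sqrt{2N}$ is a GOE matrix, and we use it to define $X_N$.

Fix $0<\eta\le\delta^{3/2}$. Let $g$ be a Fej\'er mean of $\sqrt f$ with $\|g-\sqrt f\|_\infty\le\eta$. It satisfies \eqref{eq.sym}, and has some degree $n$ in each variable. Define $\widetilde W_N$ in the same way as $W^g_N$, after replacing $U$ in \eqref{eq.ma} by the periodic extension of $U_N$. The two matrices agree for $n<i,j\le N-n$, so
\begin{equation}\label{eq.s1}
 \rank(W^g_N-\widetilde W_N)\le4n\,.
\end{equation}
Let $C_k$ be the average of the cyclic shifts by $k$ and by $-k$ on $\bbr^N$. The periodic moving average is the matrix $\sum_{k,l}\hat g_{k,l}C_kU_NC_l$, and $\Phi C_k\Phi$ is diagonal with entries $\cos(2\pi jk/N)$, $1\le j\le N$. Thus
\[
 (\Phi\widetilde W_N\Phi)(i,j)=g(i/N,j/N)H_N(i,j)\,,
\]
and hence
\begin{equation}\label{eq.s2}
 \|\Phi\widetilde W_N\Phi-X_N\|_2\le\eta\|H_N\|_2\,.
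\end{equation}
Finally, $W_N-W^g_N$ comes from a field with spectral density at most $\eta^2$. Its covariance is therefore dominated by that of $\eta H_N$, and Anderson's inequality gives
\begin{equation}\label{eq.s3}
 \Prob(\|W_N-W_N^g\|_2>s)\le\Prob(\eta\|H_N\|_2>s)\,,\quad s>0\,.
\end{equation}
By \eqref{eq.s1}--\eqref{eq.s3} and Fact \ref{f.levy}, the probability in the statement is at most $2\Prob(\|H_N\|_2>\delta^{3/2}/\eta)$ once $N\ge4n/\delta$. The coupling does not depend on $\eta$, so we may apply \eqref{eq.conc} and let $\eta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
We may assume that $\vep<1$ is rational. Apply Proposition \ref{p.graph} with $K=5$ to the game of $T_j$. Let $m_j$ be the number of vertices of the resulting graph, $\simeq_j$ its relation and $q_j$ the accompanying integer. The graphs will be placed at smaller and smaller frequencies. Define
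\[
 \ell_1:=\frac14\,,\qquad\alpha_j:=\frac{\ell_j}{4m_j}\,,\qquad\ell_{j+1}:=\frac{\alpha_j}{4q_j}\,.
\]
Split $(\ell_j/2,\ell_j]$ into $m_j$ intervals $I_{j,u}$ of length $2\alpha_j$. Write $|x|$ for the distance from $x$ to $\bbz$. By rescaling a fixed computable smooth bump function, choose smooth functions $\varphi_{j,u}$ and $\chi_j$ of $|x|$, with values in $[0,1]$, as follows. The function $\varphi_{j,u}$ vanishes for $|x|\notin I_{j,u}$, and equals $1$ when $|x|$ is in the middle half of $I_{j,u}$. The function $\chi_j$ equals $1$ for $|x|\le\ell_{j+1}$, and vanishes for $|x|\ge2\ell_{j+1}$. Set
\[
 k_j(x,y):=1-\sum_{u\not\simeq_jv}\varphi_{j,u}(x)\varphi_{j,v}(y)-\chi_j(x)\chi_j(y)\,.
\]
At each point at most one of the subtracted terms is non-zero, so $0\le k_j\le1$. Compute positive rationals $\theta_j$ such that $\theta_{j+1}\le\theta_j/(2q_j)$, and such that $\theta_jk_j$ and its derivatives of order up to $j$ are bounded by $\vep2^{-j}$. Then
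\[
 f:=\Bigl(1+\sum_{j\ge1}\theta_jk_j\Bigr)^{-1}
\]
is computable and smooth, satisfies \eqref{eq.sym}, and lies in $[1-\vep,1]$. Let $\en$ be the energy for $\psi=f$. Fix $j$, and put
\[
 \mu_j:=(1-\alpha_j)\delta_0+\alpha_j\delta_1\,,\quad e_j:=\alpha_j\Bigl(1+\frac{2\theta_j}{q_j}\Bigr)\,,\quad e_j':=\alpha_j\Bigl(1+\frac{3\theta_j}{q_j}\Bigr)\,.
\]

Suppose that $T_j$ halts. For the vertex $u$, mark the coordinates $i$ with $i/N$ in the middle half of $I_{j,u}$, and let $\Pi_N$ be given by Lemma \ref{l.proj}(3). Then $\esd(\Pi_N)\to\mu_j$. At a pair of coordinates marked for $u$ and $v$, we have $k_l=0$ for $l<j$, $k_j=\one(u\simeq_jv)$, and $k_l\le1$ for $l>j$. Since $\sum_{l>j}\theta_l\le\theta_j/q_j$,
\begin{equation}\label{eq.yes}
 \limsup_{N\to\infty}\en(\Pi_N)\le\alpha_j+\theta_j\frac{\alpha_j}{q_j}+\alpha_j\sum_{l>j}\theta_l\le e_j\,.
\end{equation}

Suppose next that $T_j$ does not halt. Partition the coordinates into $m_j+2$ classes: the sets $\{i:|i/N|\in I_{j,u}\}$, the set $Z:=\{i:|i/N|<2\ell_{j+1}\}$, and the rest. Let $\en'$ be the form \eqref{eq.energy} for this partition, with weight $1$ on the pairs $u\not\simeq_jv$ and on the pair $(Z,Z)$, and weight $1+\theta_j$ on all other pairs. As $1/f\ge1+\theta_jk_j$, we have $\en\ge\en'$.

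Regard the union of the last two classes as one new vertex, adjacent to all the others. Adding such a vertex preserves $\lambda$-density, because for $B,B'\ge0$ and $\lambda\le1$,
\[
 \lambda\Tr(B^2)+2\Tr(BB')+\Tr(B'^2)\ge\lambda\Tr[(B+B')^2]\,.
\]
Let $p_Z$ project onto the coordinates in $Z$. For a projection matrix $\Pi$, we have $\|p_Z\Pi p_Z\|_2^2\le\tau(p_Z)$. Hence, by Lemma \ref{l.proj}(1) for the enlarged graph,
\[
 \en'(\Pi)\ge\Bigl(1+\frac{5\theta_j}{q_j}\Bigr)\tau(\Pi)-\theta_j\tau(p_Z)\,,
\]
where $\tau(p_Z)\to4\ell_{j+1}=\alpha_j/q_j$. Apply Lemma \ref{l.round} to $\en'$, with $\kappa=1$ and $C=2$. It follows that if $L(\esd(A),\mu_j)<2\rho\le1/4$, then
\begin{equation}\label{eq.no}
 \en(A)\ge\alpha_j\Bigl(1+\frac{4\theta_j}{q_j}\Bigr)-\bigl[48(m_j+2)^2+12\bigr]\rho-o(1)\,,
\end{equation}
uniformly in $A$ as $N\to\infty$.

Whether or not $T_j$ halts, we can compute a rational $\rho_j\in(0,1/8]$ with $[48(m_j+2)^2+12]\rho_j<\alpha_j\theta_j/q_j$, and then a positive integer $t_j$ with
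\[
 t_j^2\ge256\rho_j^{-3}\,,\qquad t_j^2e_j'\ge1\,,\qquad\Bigl(t_j\sqrt{e_j'}-1\Bigr)^2\ge t_j^2e_j+4\,.
\]
Set $O_j:=O(\mu_j,\rho_j,t_j)$ and $r_j:=t_j^2e_j/4$. By \eqref{eq.yes}, \eqref{eq.no} and Lemma \ref{l.prob},
\begin{align*}
 \uR\bigl(O(\mu_j,\rho_j/2,t_j)\bigr)&\le r_j&&\text{if $T_j$ halts},\\
 \lR\bigl(O(\mu_j,2\rho_j,t_j)\bigr)&\ge r_j+1&&\text{if $T_j$ does not halt}.
\end{align*}
This contains the assertion for $X_N$. Dividing two matrices by $t_j\ge1$ does not increase the L\'evy distance between their $\esd$s. Proposition \ref{p.stat} therefore gives
\[
 \uR_W(O_j)\le\uR\bigl(O(\mu_j,\rho_j/2,t_j)\bigr)\,,\qquad\lR_W(O_j)\ge\lR\bigl(O(\mu_j,2\rho_j,t_j)\bigr)\,,
\]
and the assertion for $W_N$ follows.
\end{proof}

\section{Appendix}

\subsection*{Proof of Fact \ref{f.sep}}
Fix a game, and consider polynomials in non-commuting self-adjoint variables $P^x_a$. Call the polynomials $(P^x_a)^2-P^x_a$, $\sum_aP^x_a-1$, and $P^x_aP^y_b$ for $(x,a,y,b)\in\Lambda$, the relations. Say that $d\ge1$ is feasible if there is a Hermitian linear functional $\phi$ on the polynomials of degree at most $2d$ such that
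\[
 \phi(1)=1\,,\quad\phi(g^*g)\ge0\,,\quad\phi(gh)=\phi(hg)\,,\quad\phi(gRh)=0
\]
for all polynomials $g,h$ and relations $R$, whenever the degrees permit. This is a finite system of semialgebraic conditions with rational coefficients, so feasibility is decidable by Tarski's theorem.

A perfect strategy in a tracial algebra makes every $d$ feasible. Conversely, suppose that every $d$ is feasible. For a variable $P$ and a word $w$ of length less than $d$,
\[
 \phi(w^*w)-\phi(w^*P^2w)=\phi(w^*(1-P)^2w)\ge0\,.
\]
By induction and the Cauchy--Schwarz inequality, $|\phi(w)|\le1$ for all words of length at most $d$. A diagonal argument now yields a tracial state on all polynomials which vanishes on the ideal generated by the relations. In its GNS representation, the variables act as projections. They form a perfect strategy in the tracial algebra that they generate.

Consequently, the set of machines whose game has no perfect strategy in any tracial algebra is recursively enumerable. By Fact \ref{f.mip}, it is contained in the set of machines that do not halt. The latter set is not recursively enumerable, so the inclusion is strict. The game of any machine in the difference is hard, and has a perfect strategy in a tracial algebra.\qed

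\end{document}
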